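# Embedded resolution of quasianalytic spaces of arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hironaka's embedded desingularization theorem, with strict transforms and normally flat centres, for subspaces of any codimension in any quasianalytic class. The resolution is canonical. No Noetherian or coherence hypothesis is needed: a global ideal of Wronskians reduces the problem to principalization. We also construct a Denjoy–Carleman class in which the strict transform by a blowing-up with smooth centre need not exist. The example answers three questions of Bierstone and Milman in the negative.

## 1. Introduction

We prove that the singularities of a quasianalytic space of any codimension, reduced or not, can be resolved by blowings-up whose centres are smooth and lie in Hilbert–Samuel strata of the successive strict transforms (Theorems 3.3 and 3.4). This is the strong form of Hironaka's theorem [Hi1]. The existence of the strict transforms is part of the assertion.

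Bierstone and Milman proved embedded resolution of quasianalytic *hypersurfaces*, and principalization of ideals of finite type by *weak* transforms [BM3, Theorems 5.10, 5.9]. Their treatment of higher codimension in [BM2] concerns algebraic and analytic spaces, where the structure sheaf is coherent. For quasianalytic spaces, they left open even whether the strict transform is defined [BM3, Remark 5.6]. They later obtained semicontinuity of the diagram of initial exponents [BM4].

The classical foundations cannot be restored. Belotto da Silva and Kiro [BK] have recently found quasianalytic Denjoy–Carleman classes whose local rings are not Noetherian in any dimension $\ge 2$. (They also prove Noetherianity in dimension $2$ for logarithmic weights.) One can get a weak form of embedded resolution by interrupting a principalization, as Encinas and Villamayor do for schemes [EV]. That argument gives neither normally flat centres nor the intermediate strict transforms.

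Hironaka's method [Hi2] is to describe the maximal Hilbert–Samuel stratum by conditions on orders of vanishing that persist under blowing up. Local constructions of this kind are given in [BM2, Ch. III] and [W]. Our main tool is a *global* construction that uses only derivatives and determinants (Theorem 6.6). It is modelled on the Wronskian description of Weierstrass points of a curve. The same determinants generate the strict transform, and they allow us to use the principalization theorem without entering its proof.

Some restriction on the centres is necessary. Theorem 4.1 gives a Denjoy–Carleman class in which a strict transform does not exist even as a quasianalytic set. It also settles the questions in [BM3, Remarks 5.15 and 7.10].

The desingularization theorems are stated in Section 3 and proved in Section 7. Section 5 contains formal preliminaries, and Section 6 the Wronskian construction. These sections do not depend on Section 4.

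## 2. Quasianalytic classes

Throughout, $\mathcal C$ is a class of $\mathcal C^\infty$ functions satisfying [BM3, (3.1)–(3.6)]. Thus $\mathcal C$ contains the polynomials and is closed under composition, differentiation, division by a coordinate and local inversion of mappings, and a germ of class $\mathcal C$ with zero Taylor series is zero.

Write $f_\alpha=\partial^\alpha f/\alpha!$. The Denjoy–Carleman class $\mathcal C_m$ is defined by estimates $|f_\alpha|\le AB^{|\alpha|}m_{|\alpha|}$ on compact sets. Put $\mu_k=m_k/m_{k-1}$. Then $\mathcal C_m$ satisfies the axioms if
$$\{\mu_k\}\text{ is increasing},\qquad \sup \mu_k^{1/k}<\infty,\qquad \sum \frac1{k\mu_k}=\infty \tag{2.1}$$
[BM3, Sections 2, 4].

Let $M$ be a $\mathcal C$-manifold of dimension $n$. A closed $\mathcal C$-subspace $X$ is given by a sheaf of ideals $\mathcal I$ of finite type, and its support $|X|$ is a closed $\mathcal C$-subset. We write $\widehat{\mathcal I}_a\subset\widehat{\mathcal O}_a\cong\mathbb R[[x_1,\dots,x_n]]$ for the ideal generated by the Taylor series of $\mathcal I_a$. The axioms have the following immediate consequences.

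- On a connected manifold, an ideal of finite type whose completion is zero at one point is zero.
- A germ of order $\ge d$ at every point of a submanifold $C$ belongs to $\mathcal I_C^d$.
- If $\widehat{\mathcal I}_a$ is generated by elements with independent differentials, then so is $\mathcal I_a$; that is, $X$ is smooth at $a$.

We disregard components of $M$ on which $\mathcal I=0$.

If $\sigma$ is a blowing-up with smooth centre $C$, then $y$ denotes a local equation of $\sigma^{-1}(C)$. The weak transform of an ideal $\mathcal K$ is $y^{-d}\sigma^{-1}(\mathcal K)$, where $d$ is the order of $\mathcal K$ along $C$.

A rule that assigns sequences of blowings-up to given data is *canonical* if every isomorphism of the data between open subsets lifts throughout the restricted sequences, once blowings-up with empty centre are deleted.

We use two known results.

**Theorem 2.2** ([BM3, Theorem 5.9]). *Let $\mathcal K$ be an ideal of finite type with no zero stalk, and let $K\subset M$ be compact. Over a neighbourhood of $K$ there is a finite sequence of blowings-up with smooth closed centres such that:*

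1. *each centre has only normal crossings with the exceptional hypersurfaces already created;*
2. *the order of the weak transform of $\mathcal K$ is locally constant on each centre;*
3. *the last weak transform is the unit ideal.*

The algorithm behind Theorem 2.2 is canonical [BM2, Theorem 1.10, Remarks 1.15 ff., §13]. We use this additional fact only for Theorem 3.4.

**Theorem 2.3** ([BM3, Corollary 5.14]). *Every closed $\mathcal C$-subset is the image of a proper $\mathcal C$-mapping from a $\mathcal C$-manifold.*

## 3. Resolution of singularities

### Strict transforms

**Definition 3.1.** Let $\sigma:M'\to M$ be a blowing-up with smooth centre. A *strict transform* of $X$ is a closed $\mathcal C$-subspace $X'$ whose ideal satisfies
$$\sigma^{-1}(\mathcal I)\subset\mathcal I'\subset\bigcup_k\big(\sigma^{-1}(\mathcal I):y^k\big),\qquad 
\widehat{\mathcal I}'_b=\bigcup_k\big(\widehat{\sigma^{-1}(\mathcal I)}_b:y^k\big)\quad(b\in M').$$

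If the local rings are Noetherian, or if $X$ is a hypersurface, this is the usual strict transform. In general, any two strict transforms have the same completions. They therefore have the same support, the same singular set, and the same *Hilbert–Samuel function*
$$H_{X',b}(k)=\dim_{\mathbb R}\widehat{\mathcal O}_b/(\widehat{\mathcal I}'_b+\widehat{\mathfrak m}_b^{k+1}).$$
Constancy of the Hilbert–Samuel function along a smooth centre is the numerical form of normal flatness [Be].

**Definition 3.2.** $X$ is *geometrically smooth* at $a\in X$ if $H_{X,\cdot}$ is constant on a germ at $a$ of a $\mathcal C$-submanifold whose dimension is the Krull dimension of $\widehat{\mathcal O}_a/\widehat{\mathcal I}_a$.

In this case $|X|$ coincides with the submanifold near $a$ (Lemma 6.7). For a hypersurface, the condition says that a local equation is a unit times a power of a coordinate, as in [BM3, Remark 7.10].

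### Desingularization theorems

Let $\Sigma(X)$ denote either the set of points where $X$ is not smooth, or the set where it is not geometrically smooth. The following theorems hold for each choice. With the second, generically nonreduced components are resolved rather than removed.

**Theorem 3.3.** *Let $X$ be a closed $\mathcal C$-subspace of $M$, of any codimension, and let $K\subset M$ be compact. There are a neighbourhood $W$ of $K$ and blowings-up*
$$M_q\longrightarrow\cdots\longrightarrow M_1\longrightarrow M_0=W$$
*with smooth closed centres $C_{j+1}\subset M_j$, for which successive strict transforms $X_j\subset M_j$ of $X_0=X|W$ exist. If $E_j$ is the accumulated exceptional divisor, then:*

1. *$C_{j+1}$ has only normal crossings with $E_j$, and $H_{X_j,\cdot}$ is locally constant on $C_{j+1}$.*
2. *Either $C_{j+1}\subset\Sigma(X_j)$, or $\Sigma(X_j)=\emptyset$ and $C_{j+1}\subset |X_j|\cap E_j$.*
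3. *$\Sigma(X_q)=\emptyset$. The manifold $|X_q|$ has only normal crossings with $E_q$, and none of its components lies in $E_q$.*

By (2), the composite is an isomorphism over $W\setminus\Sigma(X)$. By (1), its Jacobian determinant is locally a unit times a monomial in the equations of $E_q$. For hypersurfaces we recover [BM3, Theorem 5.10].

**Theorem 3.4.** *The sequences in Theorem 3.3 can be chosen canonically. In particular, there is a proper $\mathcal C$-mapping $M'\to M$ whose restriction over each relatively compact open set is such a resolution, and to which every local isomorphism of $(M,X)$ lifts.*

## 4. Strict transforms need not exist

Let $Q=[-1,1]^2$, with coordinates $(x,y)$, and put $\varphi=y^2-x^5$. Write $z=(z_1,z_2)$.

**Theorem 4.1.** *There are a sequence $m$ satisfying (2.1) and a $\mathcal C^\infty$ mapping $u:Q\to\mathbb R^2$, with $u(0)=0$, such that:*

1. *$\varphi u$ is of class $\mathcal C_m$ in the interior of $Q$;*
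2. *every $\mathcal C_m$ germ at $0\in\mathbb R^4$ that vanishes on the surface $\Gamma=\{z=u(x,y)\}$ vanishes on the three-dimensional set $Y=\{\varphi=0\}$.*

**Corollary 4.2.** *In the class $\mathcal C=\mathcal C_m$:*

1. *There are a closed $\mathcal C$-subset $X_1$ and a hyperplane $L$ such that $\dim(X_1\setminus L)=2$, but every closed $\mathcal C$-subset containing $X_1\setminus L$ has dimension $\ge3$.*
2. *There is a closed $\mathcal C$-subspace that has no strict transform by a certain blowing-up with smooth centre in its singular set.*
3. *There is a hypersurface whose geometrically singular locus is not a $\mathcal C$-subset.*

These statements answer the questions in [BM3, Remarks 5.15, 5.6 and 7.10], respectively.

*Proof.* (1) Add a variable $s$, and take $X_1=\{s=\varphi,\ \varphi z=\varphi u\}$ and $L=\{s=0\}$. In the manifold $\{s=\varphi\}$, the set $X_1\setminus L$ is $\Gamma\setminus Y$, which is dense in $\Gamma$. Apply Theorem 4.1.

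(2) Add another variable $s'$, and blow up $\{s=s'=0\}$. Consider the ideal
$$(s,s')^2\cdot(s',\ s-\varphi,\ \varphi z-\varphi u).$$
In the chart $s'=sv$, the formal saturation at every point contains $v$, $s-\varphi$ and the Taylor series of the components of $z-u$. The support of a strict transform in this chart would be a $\mathcal C$-subset of dimension $2$ containing $(X_1\setminus L)\times\{0\}$. This contradicts (1).

(3) Take the equation $|\varphi z-\varphi u|^2$. It is geometrically singular on $\Gamma\setminus Y$, where its zero set has codimension $2$. It is geometrically smooth at the points of $Y\setminus\Gamma$ with $(x,y)\ne0$, and these accumulate at $0$. Apply Theorem 4.1. $\square$

The effect of nonreal branches tangent to the real plane on division was studied by Thilliez [T]. Localized quotients, their polynomial approximation, and weights with plateaux are used in [BK] to construct a smooth quotient outside the class. We use the same devices, but must exclude nonlinear relations as well. This is the purpose of Lemma 4.3.

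Put $\|f\|=\sup_{\alpha}\sup_Q|f_\alpha|/|\alpha|!$. Call a germ *Gevrey* if $|f_\alpha|\le AB^{|\alpha|}|\alpha|!$ near $0$. Choose $\chi$ supported in $[-\frac14,\frac14]^2$, equal to $1$ near $0$, with $|\chi_\alpha|\le A^{|\alpha|+1}|\alpha|!^{1/4}$. For $i\ge1$, set
$$\rho_i=2^{-i},\qquad \varepsilon_i=\exp(-\rho_i^{-2}),\qquad \chi_i(x,y)=\chi\big((x+\rho_i)/\rho_i,\ y/\rho_i\big).$$
The $\chi_i$ have disjoint supports, and $\varphi\ge(3\rho_i/4)^5$ on the support of $\chi_i$. Choose unit vectors $\theta_i\in\mathbb R^2$ so that infinitely many values each occur infinitely often. Put
$$U=\sum_i\varepsilon_i\theta_i\,\chi_i/\varphi .$$
The series converges in $\mathcal C^\infty$. Since $\rho^{-k}k!^{-1/2}\le\exp(\rho^{-2}/2)$, we also have $\|\varepsilon_i\chi_i\|=O(\varepsilon_i^{1/2})$.

**Lemma 4.3.** *If $F$ is a Gevrey germ at $0\in\mathbb R^4$ and $F(x,y,U(x,y))=0$, then $\widehat F(t^2,t^5,z)=0$.*

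*Proof.* Fix a value $\theta$ that occurs infinitely often, and fix $j\ge0$. Let $c_k(x,y)$ be the coefficient of $s^k$ in the Taylor expansion of $F(x,y,s\theta)$. Let $i\to\infty$ with $\theta_i=\theta$, and drop the index. Put $\tau=\rho^{1/2}$, $\ell=\tau^5$ and $D=\lfloor\rho^{-2}/2\rfloor$.

On the segment $x=-\rho$, $|y|\le\ell$, we have $U=\varepsilon\theta/(y^2+\ell^2)$. Taylor's formula gives
$$\sum_{k\le j}c_k(-\rho,y)\,\varepsilon^k(y^2+\ell^2)^{j-k}=O(\varepsilon^{j+1}\ell^{-2}).$$
Let $T_k(y)$ be the Taylor polynomial of degree $D$ of $c_k(-\rho,\cdot)$ at $0$. Since $\ell(D+1)\le\tau$, the error on the segment is at most $A(B\tau)^{D+1}=O(\varepsilon^{j+1})$. Thus the polynomial
$$R(y)=\sum_{k\le j}T_k(y)\,\varepsilon^k(y^2+\ell^2)^{j-k}$$
is $O(\varepsilon^{j+1}\ell^{-2})$ on $[-\ell,\ell]$.

Bernstein's inequality for polynomials on ellipses gives
$$|R(\sqrt{-1}\,\ell)|\le(1+\sqrt2)^{D+2j}\sup_{[-\ell,\ell]}|R|.$$
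Since $(1+\sqrt2)^D\le\varepsilon^{-1/2}$, we get $T_j(\sqrt{-1}\,\ell)=O(\varepsilon^{1/2}\ell^{-2})$. This is smaller than every power of $\tau$.

For fixed $N$, the terms of $T_j(\sqrt{-1}\,\ell)$ of degree $\ge N$ contribute at most $\sum_{k\ge N}A(B\tau)^k=O(\tau^N)$. Hence $T_j(\sqrt{-1}\,\ell)$ has the asymptotic expansion $\widehat c_j(-\tau^2,\sqrt{-1}\,\tau^5)$, which must be zero. So $\widehat c_j(t^2,t^5)=0$.

Thus the part of $\widehat F(t^2,t^5,z)$ of degree $j$ in $z$ vanishes on infinitely many lines, and is zero. $\square$

*Proof of Theorem 4.1.* Consider the Fréchet space of $\mathcal C^\infty$ mappings $u:Q\to\mathbb R^2$ with $u(0)=0$ and $\|\varphi u\|<\infty$, with this norm and the $\mathcal C^\infty$ seminorms. Let $\mathcal E$ be the closure of the polynomial mappings in this space.

*First, $U\in\mathcal E$.* The series for $U$ converges in this space, and multiplication by $\varphi$ is continuous for $\|\cdot\|$. So it suffices to approximate $\psi=\chi_i/\varphi$ by polynomials in the norm $\|\cdot\|$. We have $|\psi_\alpha|\le A_i^{|\alpha|+1}|\alpha|!^{1/4}$. The convolutions of $\psi$ with Gaussians obey the same bounds and tend to $\psi$ in $\mathcal C^\infty$, hence in $\|\cdot\|$. They are entire, so by Cauchy's estimates they are limits of their Taylor polynomials in $\|\cdot\|$.

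*Relations.* Let $\mathcal B_N$ be the set of $u\in\mathcal E$ for which there is $F\in\mathcal C^\infty([-1/N,1/N]^4)$ such that:

- $|F_\alpha|\le N^{|\alpha|+1}|\alpha|!$ for all $\alpha$;
- $F$ vanishes on the part of the graph of $u$ in the open cube;
- some coefficient of degree $\le N$ of $\widehat F(t^2,t^5,z)$ has modulus $\ge1/N$.

By the Arzelà–Ascoli theorem, $\mathcal B_N$ is closed. Let $p\in\mathcal E$ be polynomial and $\eta\neq0$. Lemma 4.3, applied to $F(x,y,p(x,y)+\eta z)$, shows that $p+\eta U\notin\mathcal B_N$. Hence $\mathcal B_N$ is nowhere dense.

*The weight.* For each $d\ge1$, choose $e(d)>d$ with $\sum_{d<k\le e(d)}1/k\ge d$. Let $\mathcal U_N$ consist of those $u\in\mathcal E$ such that $\|\varphi u-f\|<1/e(d)!$ for some $d\ge N$ and some polynomial mapping $f$ of degree $\le d$. This set is open and contains the polynomial elements of $\mathcal E$. By Baire's theorem, there is $u\in\bigcap\mathcal U_N\setminus\bigcup\mathcal B_N$.

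Choose such degrees $d_j$ for $u$, with $e(d_j)<d_{j+1}$. Put $\mu_k=d_j$ if $d_j<k\le e(d_j)$, and $\mu_k=k$ otherwise. Then $m_k=\mu_1\cdots\mu_k$ satisfies (2.1), and $m_k\le k!$. If $d_j<|\alpha|\le d_{j+1}$, then
$$|(\varphi u)_\alpha|\le|\alpha|!/e(d_j)!\le m_{|\alpha|}.$$
This proves (1).

A $\mathcal C_m$ germ $F$ vanishing on $\Gamma$ is Gevrey. Since $u$ lies in no $\mathcal B_N$, we have $\widehat F(t^2,t^5,z)=0$. Quasianalyticity gives (2). $\square$

## 5. The Hilbert–Samuel function

The facts in this section are classical in substance; cf. [Hi1, Ch. III], [Be], [S], [BM1, Theorem 5.2.1]. We prove them in the form needed.

Let $J\ne0$ be an ideal of $\mathbb R[[x_1,\dots,x_n]]$, with ideal of initial forms $\operatorname{in}J$. List the degrees of a homogeneous vector space basis of $\operatorname{in}J$ as
$$\nu(J)=(\nu_1\le\nu_2\le\cdots),\qquad\text{and put}\quad w_r(J)=\nu_1+\dots+\nu_r .$$
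The Hilbert–Samuel function of the quotient is $H_J(k)=\binom{n+k}{n}-\#\{i:\nu_i\le k\}$. The sequences $\nu$, $w$ and $H$ determine one another, and their lexicographic orders agree. Inequalities between sequences $\nu$ are always lexicographic.

A *standard system* of $J$ is a finite family $(g_l,d_l)$, with $g_l\in J$ and $\operatorname{ord}g_l\ge d_l\ge1$, such that the homogeneous parts of degree $d_l$ of the $g_l$ generate $\operatorname{in}J$. Some of these parts may be zero. By successive approximation, every $f\in J$ is then $\sum a_lg_l$ with $\operatorname{ord}a_l\ge\operatorname{ord}f-d_l$.

**Lemma 5.1.**

1. *If $\nu(J_i)$ converges termwise to a sequence of integers $\nu$, then $\nu(J_i)\le\nu$ for large $i$.*
2. *For fixed $n$, the set of all $\nu(J)$ is well-ordered.*
3. *For each $\nu$ there is $k$ such that $\operatorname{in}J$ is generated in degrees $\le k$ whenever $\nu(J)=\nu$.*

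*Proof.* Let $\mathfrak N_i\subset\mathbb N^n$ be the set of leading exponents of $\operatorname{in}J_i$, for a fixed monomial order. Its list of degrees is $\nu(J_i)$. Any subsequence has a further subsequence along which the characteristic functions of the $\mathfrak N_i$ converge pointwise, to that of a set $\mathfrak N=\mathfrak N+\mathbb N^n$. The list of degrees of $\mathfrak N$ is $\nu$. By Dickson's lemma, $\mathfrak N$ has finitely many vertices, so eventually $\mathfrak N\subset\mathfrak N_i$. This proves (1).

A strictly decreasing sequence would converge termwise to a limit smaller than all its members. So (2) follows from (1).

If every $\nu(J_i)=\nu$, the inclusion above is an equality. Along the subsequence, $\operatorname{in}J_i$ is then generated in the degrees of the vertices of $\mathfrak N$. This proves (3). $\square$

**Lemma 5.2.** *Let $J$ be a proper ideal of $\mathbb R[[u,v]]$, where $v=(v_1,\dots,v_s)$. Suppose that $J_0=J|_{v=0}\neq0$, and put $J_0^+=J_0\,\mathbb R[[u,v]]$. Then $H_J\le H_{J_0^+}$ pointwise. Equality holds if and only if*

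*(a) $v$ is a regular sequence modulo $J$, and*

*(b) every element of $J_0$ is the restriction of an element of $J$ of the same order.*

*In the case of equality:*

1. *There are $m_i\in J$ of order $\nu_i(J_0)$ whose initial forms restrict to a basis of $\operatorname{in}J_0$. For any such $m_i$, every element of $J$ is a convergent sum $\sum c_i(v)m_i$.*
2. *If $g_l\in J$, $\operatorname{ord}g_l\ge d_l$, and $(g_l|_{v=0},d_l)$ is a standard system of $J_0$, then $(g_l,d_l)$ is a standard system of $J$.*

*Proof.* Let $s=1$, and let $\mathfrak m$ be the maximal ideal of $B=\mathbb R[[u,v]]/J$. Multiplication by $v$ from $B/\mathfrak m^k$ to $B/\mathfrak m^{k+1}$ gives
$$H_J(k)-H_J(k-1)=H_{J_0}(k)-\dim\big((\mathfrak m^{k+1}:v)/\mathfrak m^k\big).$$
This proves the inequality. Equality forces $(\mathfrak m^{k+1}:v)=\mathfrak m^k$ for all $k$, which implies (a). It also implies (b): if $f_0+vh\in J$ and $\operatorname{ord}f_0=k+1$, then $h$ can be changed by an element of $J$ so as to have order $\ge k$. Induction on $s$ gives the inequality and the necessity of (a) and (b) in general.

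Conversely, assume (a) and (b). The $m_i$ exist by (b). By (a), $J\cap(v)=(v)J$. So every $f\in J$ is congruent modulo $(v)J$ to a sum $\sum c_im_i$ with constant $c_i$. Iteration gives (1).

The forms $v^\gamma\operatorname{in}m_i$ are linearly independent, as one sees from their terms of lowest degree in $v$. By (1), they are a basis of $\operatorname{in}J$. Hence $H_J=H_{J_0^+}$. Taking $m_i$ of the form $u^\alpha g_l$ gives (2). $\square$

### Effect of blowing up

Let $A=\mathbb R[[z,t]]$ and $P=(z)$. After a linear change of $z$, the blowing-up of $\{z=0\}$ is given at any chosen point over $0$ by
$$\sigma^*:A\to A'=\mathbb R[[y,u,t]],\qquad z=(y,yu).$$

**Proposition 5.3.** *Let $(g_l,d_l)$ be a standard system of $J$ with $g_l\in P^{d_l}$. Put $g_l'=y^{-d_l}\sigma^*g_l$, and let $J'$ be the ideal generated by the $g'_l$.*

1. *$J'=\bigcup_k(\sigma^*(J)A':y^k)$.*
2. *If $\operatorname{ord}g'_l\ge d_l$ for all $l$, then $\nu(J')=\nu(J)$, and $(g'_l,d_l)$ is a standard system of $J'$.*
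3. *A nonzerodivisor modulo $J$ pulls back to a nonzerodivisor modulo $J'$.*

*Proof.* The part $F_l$ of degree $d_l$ of $g_l$ depends only on $z$, and $g'_l|_{y=t=0}=F_l(1,u)$. We may assume that $J'$ is proper.

Let $f\in J\cap P^e$. Its initial form is $\sum B_lF_l$, with homogeneous $B_l\in P^{e-d_l}$. (Nonpositive powers of $P$ mean $A$.) Subtracting $\sum B_lg_l$ and iterating, we get
$$f=\sum b_lg_l,\qquad b_l\in P^{e-d_l},\quad\operatorname{ord}b_l\ge\operatorname{ord}f-d_l .$$
Apply this to $f=\sum A_lg_l$, where $\sum A_l(z)F_l=0$ is a homogeneous relation of degree $e$. Then $\operatorname{ord}f>e$, so $b_l'=y^{d_l-e}\sigma^*b_l\in(y,t)$, and
$$\sum\big(A_l(1,u)-b'_l\big)g'_l=0.$$
The relations $(A_l(1,u))$ generate all relations among the $F_l(1,u)$ in $\mathbb R[[u]]$. Thus all these relations lift, and $J'\cap(y,t)=(y,t)J'$. Equivalently, the first Koszul homology of $(y,t)$ on $A'/J'$ vanishes. So $(y,t)$ is a regular sequence modulo $J'$. In particular $J'$ is saturated with respect to $y$, which proves (1).

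Under the hypothesis of (2), each $F_l(1,u)$ has degree $\le d_l$ and order $\ge d_l$. So the $F_l$ do not depend on $z_1$, and $(F_l(1,u),d_l)$ is a standard system of $J'|_{y=t=0}$. Lemma 5.2, with $v=(y,t)$, gives (2).

Finally, $A'$ is a completion of $A[z/z_1]$, and saturation commutes with flat extension. So $A'/J'$ is flat over the subring $(A/J)[z/z_1]$ of $(A/J)[1/z_1]$. This gives (3). $\square$

## 6. Wronskians

Write $\nu(a)=\nu(\widehat{\mathcal I}_a)$ and $w_r(a)=w_r(\widehat{\mathcal I}_a)$.

Let $\mathcal W_{r,e}$ be the sheaf of ideals generated by all determinants
$$\det(P_ig_j)_{1\le i,j\le r},$$
where the $g_j$ are sections of $\mathcal I$, and the $P_i$ are differential operators of class $\mathcal C$ whose orders have sum $\le e$. Let $\mathcal V_{r,e}$ be generated by those determinants in which $P_1$ is the identity. Then $\mathcal V_{r,e}\subset\mathcal I\cap\mathcal W_{r,e}$. The same definitions apply to ideals of formal power series.

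**Lemma 6.1.**

1. *The ideals $\mathcal W_{r,e}$ and $\mathcal V_{r,e}$ are of finite type, and their formation commutes with completion.*
2. *$\operatorname{ord}_a\mathcal W_{r,e}\ge w_r(a)-e$, and $\mathcal W_{r,e}$ is the unit ideal at $a$ if $e\ge w_r(a)$. The same holds for formal ideals.*
3. *$\nu(x)\le\nu(a)$ for all $x$ near $a$.*

*Proof.* (1) In coordinates, it suffices to take $P_i=\partial^{\beta_i}$. Let $\sum_{|\gamma|\le e}c_\gamma(x)X^\gamma$ be the Taylor polynomial of degree $e$ of a function $h$ at $x$. Then
$$\partial^\beta(hg)=\sum_\gamma c_\gamma\,\partial^\beta(x^\gamma g),\qquad|\beta|\le e.$$
By multilinearity, we may therefore take each $g_j$ to be $x^\gamma f$, where $|\gamma|\le e$ and $f$ belongs to a finite set of generators of $\mathcal I$. The argument applies equally to formal series.

(2) A determinant is zero if the $g_j$ are linearly dependent over $\mathbb R$. Otherwise, a constant linear change makes their initial forms independent. Then $\sum\operatorname{ord}g_j\ge w_r(a)$, and the estimate follows by expansion.

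For the second assertion, choose $g_j$ of order $\nu_j$ whose initial forms have distinct leading monomials $x^{\beta_j}$. Suitably ordered, the matrix $(\partial^{\beta_i}g_j(a))$ is triangular with nonzero diagonal.

(3) By (2), each $w_r$ is upper semicontinuous. Suppose that $x_i\to a$ and $\nu(x_i)>\nu(a)$. For each $r$, it follows that $w_s(x_i)=w_s(a)$ for all $s\le r$ and large $i$. This contradicts Lemma 5.1(1). $\square$

Now fix a value $\nu$ taken at a point of $X$, with partial sums $w_r$. Let $k$ be the least integer provided by Lemma 5.1(3), and let $R=\#\{i:\nu_i\le k\}$. Define
$$\mathcal G_d=\mathcal V_{R,\,w_R-d}\quad(1\le d\le k),\qquad D=k!,\qquad \mathcal K=\sum_{d=1}^k\mathcal G_d^{\,D/d}.$$
These are global ideals of finite type, determined by $\mathcal I$ and $\nu$.

**Lemma 6.2.** *If $\nu(a)=\nu$, then local generators of the $\mathcal G_d$, each paired with its index $d$, form a standard system of $\widehat{\mathcal I}_a$.*

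*Proof.* By Lemma 6.1, $\operatorname{ord}_a\mathcal G_d\ge d$. Choose $g_j\in\mathcal I_a$ and $\beta_j$, for $j\le R$, as in the proof of Lemma 6.1(2). Then $\Delta=\det(\partial^{\beta_i}g_j)$ is a unit, and the initial forms of the $g_j$ generate $\operatorname{in}\widehat{\mathcal I}_a$.

Let $G_i$ be the determinant obtained by replacing the $i$th row by $(g_1,\dots,g_R)$. Then $G_i\in\mathcal G_{\nu_i}$, and Cramer's rule gives
$$\Delta\, g_j=\sum_iG_i\,\partial^{\beta_i}g_j .$$
Here $\operatorname{ord}G_i\ge\nu_i$ and $\operatorname{ord}\partial^{\beta_i}g_j\ge\nu_j-\nu_i$. Taking terms of degree $\nu_j$ shows that $\operatorname{in}g_j$ lies in the ideal generated by the parts of degree $\nu_i$ of the $G_i$. $\square$

**Corollary 6.3.** *If $H_{X,\cdot}$ is locally constant on a smooth closed centre $C\subset |X|$, then a strict transform exists. Over a neighbourhood of the part of $C$ where $\nu(x)=\nu$, it is given by*
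$$\mathcal I'=\sigma^{-1}(\mathcal I)+\sum_d y^{-d}\sigma^{-1}(\mathcal G_d).$$

*Proof.* Along this part of $C$ we have $\mathcal G_d\subset\mathcal I_C^d$, so Lemma 6.2 and Proposition 5.3(1) apply. Off the exceptional divisor, $\mathcal I'=\sigma^{-1}(\mathcal I)$. Hence the definitions for different $\nu$ glue. $\square$

### Wronskians in families

For an ideal $\mathcal J\subset\mathbb R[[p,\xi]]$, let $\Pi_{r,e}(\mathcal J)\subset\mathbb R[[p]]$ be generated by the determinants
$$\det\big(\partial_\xi^{\beta_i}h_j(p,0)\big),\qquad h_1,\dots,h_r\in\mathcal J,\quad\sum|\beta_i|\le e .$$
Suppose that equality holds in Lemma 5.2 for $\mathcal J$ and $\mathcal J_0=\mathcal J|_{p=0}$. Since ideals of $\mathbb R[[p]]$ are closed, multilinearity gives:

$(*)$ It suffices to take for the $h_j$ distinct members of a sequence $m_1,m_2,\dots$ as in Lemma 5.2(1). In particular, $\operatorname{ord}\Pi_{r,e}(\mathcal J)\ge w_r(\mathcal J_0)-e$.

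Here is the basic example. Let $\nu(a)=\nu$ and $J=\widehat{\mathcal I}_a$, and let $(g_l,d_l)$ be the standard system of Lemma 6.2. Choose products $x^{\alpha_s}g_{l_s}$ of order $|\alpha_s|+d_{l_s}=\nu_s$ whose initial forms are a basis of $\operatorname{in}J$.

For a formal mapping $\phi(p)$ with $\phi(0)=a=0$, let $\mathcal J^\phi$ be generated by the series $f(\phi(p)+\xi)$, $f\in J$. It is the image of $J\,\mathbb R[[p,\xi]]$ under an automorphism, and $\mathcal J^\phi_0=J$. So $(*)$ applies, with
$$m_s=\xi^{\alpha_s}g_{l_s}(\phi(p)+\xi).$$
Moreover, $\phi^*\widehat{\mathcal W}_{r,e}\subset\Pi_{r,e}(\mathcal J^\phi)$.

**Lemma 6.4.** *Suppose that $\nu(x)\le\nu$ on $M$. Then $S=\{\nu(x)=\nu\}$ is open and closed in $Z=\{\operatorname{ord}_x\mathcal K\ge D\}$.*

*Proof.* By Lemma 6.2, $S\subset Z$. By Theorem 2.3, $Z$ is the image of a proper $\mathcal C$-mapping $\phi:N\to M$. Suppose that $\phi(c)=a\in S$.

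Each $g_l$ has order $\ge d_l$ at all points of $Z$ near $a$, so $m_s\in(\xi)^{\nu_s}$. By $(*)$, $\phi^{-1}(\mathcal W_{r,e})$ has zero completion at $c$ whenever $e<w_r$. It therefore vanishes on the component of $N$ containing $c$. On this component, $w_r(\phi(\cdot))\ge w_r$ for all $r$, so $\nu(\phi(\cdot))=\nu$ by maximality.

Thus both $S$ and $Z\setminus S$ are images of unions of components of $N$, and both are closed. $\square$

The next proposition treats a whole sequence of blowings-up at once. Let $\sigma$ be a composite of blowings-up with smooth centres, and let $\sigma(b)=a$, where $\nu(a)=\nu$. Let $Y\in A'=\widehat{\mathcal O}_b=\mathbb R[[p]]$ be the product of the pull-backs of the local equations $y$, one for each blowing-up. We take $y=1$ off the exceptional divisor.

**Proposition 6.5.** *Let $J'\subset A'$ be an ideal such that $\sigma^*g_l=Y^{d_l}g'_l$ with $g'_l\in J'$, for all $l$. Then $\nu(J')\le\nu$. If equality holds, then*
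$$\operatorname{ord}_b\big(Y^{e-w_r}\sigma^{-1}(\mathcal W_{r,e})\big)\ge w_r-e\qquad\text{for all } r \text{ and } e\le w_r .$$

*Proof.* We may assume that $J'$ is proper.

Under one blowing-up, the chart formulas show that $y$ times any vector field lifts to a vector field preserving $(y)$. By induction, $Y\partial/\partial x_i$ lifts to a vector field $\delta_i$ with $\delta_iY\in(Y)$. The derivations $\partial_i=\delta_i/Y$ of $A'[1/Y]$ commute, and $\partial_iY\in A'$. The identity
$$Y^{|\beta|+1}\partial_i\partial^\beta=\big(\delta_i-|\beta|\,(\partial_iY)\big)\circ Y^{|\beta|}\partial^\beta$$
shows that each $Y^{|\beta|}\partial^\beta$ preserves both $A'$ and $(Y)$. Therefore
$$Tf=\sum_\beta\frac{\eta^\beta}{\beta!}\,Y^{|\beta|}\partial^\beta f$$
defines a ring homomorphism $A'\to\mathbb R[[p,\eta]]$ such that
$$Tf\equiv f\bmod(\eta),\qquad TY\in(Y),\qquad T(\sigma^*g)=g(\sigma(p)+Y\eta).$$

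Let $\mathcal J$ be the ideal generated by $T(J')$, and put $\mathcal J_0=\mathcal J|_{p=0}$. Substitute $x=\sigma(p)$ and $\xi=Y\eta$ in $m_s=\xi^{\alpha_s}g_{l_s}(x+\xi)$. The result is $Y^{\nu_s}h_s$, where
$$h_s=\eta^{\alpha_s}(TY/Y)^{d_{l_s}}\,Tg'_{l_s}\in\mathcal J .$$
Comparing coefficients of $\eta^\beta$ gives
$$\sigma^*\big(\partial_\xi^\beta m_s(x,0)\big)=Y^{\nu_s-|\beta|}\,\partial^\beta_\eta h_s(p,0).$$
For any $r$ distinct indices $s$, the sum of the $\nu_s$ is at least $w_r$. So $(*)$, in the basic example with $\phi$ the identity, gives
$$\sigma^*\widehat{\mathcal W}_{r,e}\subset Y^{w_r-e}\,\Pi_{r,e}(\mathcal J),\qquad e\le w_r.\tag{$**$}$$

Take $e=w_r$. By Lemma 6.1(2), $\Pi_{r,w_r}(\mathcal J)$ is the unit ideal. Setting $p=0$, we see that $\mathcal J_0\ne0$ and, by the same lemma, that $w_r(\mathcal J_0)\le w_r$ for all $r$.

The homomorphism $T$ extends to an automorphism of $\mathbb R[[p,\eta]]$ fixing $\eta$. Hence, by Lemma 5.2,
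$$H_{J'\mathbb R[[p,\eta]]}=H_{\mathcal J}\le H_{\mathcal J_0^+}.$$
The two outer functions are the $n$-fold partial sums of $H_{J'}$ and $H_{\mathcal J_0}$. Partial summation preserves the lexicographic order, so
$$\nu(J')\le\nu(\mathcal J_0)\le\nu .$$

If $\nu(J')=\nu$, then $\nu(\mathcal J_0)=\nu$ and $H_{\mathcal J}=H_{\mathcal J_0^+}$. Now $(*)$ applies to $\mathcal J$, and gives $\operatorname{ord}\Pi_{r,e}(\mathcal J)\ge w_r-e$. The assertion follows from $(**)$. $\square$

### A global presentation

**Theorem 6.6.** *Suppose that $\nu(x)\le\nu$ on $M$, and replace $M$ by the open neighbourhood $M\setminus(Z\setminus S)$ of $S$. Consider any sequence of blowings-up with smooth closed centres*
$$C_{j+1}\subset S_j:=\{\operatorname{ord}\mathcal K_j\ge D\},$$
*where $\mathcal K_j$ is the weak transform of $\mathcal K$. Then strict transforms $X_j$ exist. At every $b\in M_j$,*
$$\operatorname{ord}_b\mathcal K_j\le D\qquad\text{and}\qquad\nu(\widehat{\mathcal I}_{X_j,b})\le\nu,$$
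*and each inequality is an equality precisely on $S_j$.*

*Proof.* Starting from $\mathcal G_{0,d}=\mathcal G_d$ and $\mathcal I_0=\mathcal I$, put
$$\mathcal G_{j+1,d}=y^{-d}\sigma_{j+1}^{-1}(\mathcal G_{j,d}),\qquad
\mathcal I_{j+1}=\sigma_{j+1}^{-1}(\mathcal I_j)+\sum_d\mathcal G_{j+1,d}.$$
We show by induction that:

- these are ideals of finite type, the $\mathcal I_j$ define successive strict transforms, and $\mathcal K_j=\sum_d\mathcal G_{j,d}^{D/d}$;
- at each $b\in S_j$, we have $\nu(\widehat{\mathcal I}_{j,b})=\nu$, and generators of the $\mathcal G_{j,d}$ form a standard system. In particular, $\operatorname{ord}_b\mathcal K_j=D$.

For $j=0$, this follows from Lemmas 6.2 and 6.4. Assume it for $j$. Then $\mathcal G_{j,d}\subset\mathcal I_{C_{j+1}}^d$, and $\mathcal K_j$ has order exactly $D$ along the centre. Proposition 5.3(1) gives the first assertion for $j+1$. Every point of $S_{j+1}$ lies over $S_j$, so Proposition 5.3(2) gives the second.

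It remains to show that $\nu(\widehat{\mathcal I}_{j,b})<\nu$ if $b\notin S_j$. This is clear if $b$ does not lie over $S$. Otherwise, apply Proposition 6.5 with $J'=\widehat{\mathcal I}_{j,b}$. It gives $\nu(J')\le\nu$. Since $\mathcal G_d\subset\mathcal W_{R,w_R-d}$, equality would imply $\operatorname{ord}_b\mathcal G_{j,d}\ge d$ for all $d$; that is, $b\in S_j$. $\square$

**Lemma 6.7.**

1. *Suppose that $X$ is geometrically smooth at $a$, with submanifold $N=\{z=0\}$ as in Definition 3.2. Then $|X|=N$ near $a$, and $\widehat{\mathcal I}_{N,a}$ is a minimal prime of $\widehat{\mathcal I}_a$. Moreover, $g_l\in\mathcal I_N^{d_l}$, and the parts $F_l(z)$ of degree $d_l$ of the $g_l$ have no common zero other than $z=0$.*
2. *For either meaning of $\Sigma$, the set $\Sigma(X)$ is closed, and it meets each level set $S=\{\nu(x)=\nu\}$ in an open and closed subset of $S$.*

*Proof.* (1) By Lemma 6.2, applied along $N$, we have $g_l\in\mathcal I_N^{d_l}$. Hence $\widehat{\mathcal I}_a\subset\widehat{\mathcal I}_{N,a}$. The hypothesis on dimension shows that this prime is minimal and that $\mathbb R[z]/(F_l)$ is finite-dimensional. Since $g_l=F_l(z)+o(|z|^{d_l})$ near $a$, we get $|X|=N$ there.

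(2) Closedness follows from the definitions and (1). The Hilbert–Samuel function detects smoothness. So it remains to treat a point $a\in S$ that is a limit of geometrically smooth points of $S$. Let $p$ be the Krull dimension, which is determined by $\nu$.

Let $F_l$ be the part of degree $d_l$ of $g_l$ at $a$. The derivatives of order $d_l-1$ of the $F_l$ span a space $V$ of linear forms, and $F_l\in\mathbb R[V]$. Hence $\dim V\ge n-p$. Choose $n-p$ of the corresponding derivatives of the $g_l$ with independent differentials. They vanish on $S$, and define a connected $p$-dimensional manifold $N$ near $a$.

Since $S$ contains $p$-dimensional manifolds arbitrarily near $a$, it contains an open subset of $N$. By quasianalyticity, every $\mathcal W_{r,e}$ with $e<w_r$ vanishes on $N$. By Lemma 6.1, $N\subset S$ near $a$. So $X$ is geometrically smooth at $a$. $\square$

## 7. Proof of the desingularization theorems

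We first adapt Theorem 2.2 to the presence of earlier exceptional divisors.

**Lemma 7.1.** *Let $\mathcal K$ be an ideal of finite type of order $\le D$ everywhere, where $D\ge1$. Let $E$ be a finite collection of smooth closed hypersurfaces with only normal crossings. For a sequence of blowings-up, let $E_j$ consist of the strict transforms of the members of $E$ and the new exceptional hypersurfaces. Let $S_j$ denote either*

*(a) the set $\{\operatorname{ord}\mathcal K_j=D\}$, or*

*(b) the intersection of this set with the union of the strict transforms of the members of $E$.*

*Over a neighbourhood of any compact set, there is a finite sequence with smooth closed centres $C_{j+1}\subset S_j$, having only normal crossings with $E_j$, for which the last $S_j$ is empty.*

*Proof.* Apply Theorem 2.2 to $\mathcal K\cdot\prod_{L\in E}\mathcal I_L$. Order is additive on products, so the weak transform of the product is the product of the weak transforms. The orders of the factors are upper semicontinuous, and their sum is locally constant on each centre. So each of them is locally constant there.

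Thus a centre locally lies in every old hypersurface that it meets. The members of $E_j$ that meet the centre at a point without locally containing it are therefore new, and their equations have independent differentials on the centre. By induction, $E_j$ and the centre simultaneously have only normal crossings.

The order of each factor does not increase under these blowings-up, by the formula $g'|_{y=t=0}=F(1,u)$ in Section 5. So $S_j$ is closed, and $S_{j+1}$ lies over $S_j$. Each component of a centre is contained in $S_j$ or disjoint from it.

Omit the components of the second kind. By induction, the original and the modified sequences are isomorphic near $S_j$, together with their ideals and divisors. The modified sequence has the required properties. $\square$

*Proof of Theorem 3.3.* Every blowing-up below is proper. So any shrinking of $M_j$ around the inverse image $K_j$ of $K$ can be achieved by shrinking $W$.

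**Lowering the Hilbert–Samuel function.** Suppose that we have reached $(M_j,X_j,E_j)$, and that $\Sigma=\Sigma(X_j)$ meets $K_j$. By Lemma 6.1(3), $\nu(x)$ has a maximum $\nu$ on $\Sigma\cap K_j$. After shrinking, $\nu(x)\le\nu$ on $\Sigma$. Then
$$S=\Sigma\cap\{\nu(x)=\nu\}$$
is closed in $M_j$.

By Lemmas 6.1(3), 6.4 and 6.7(2), $S$ has an open neighbourhood in which $\nu(x)\le\nu$ and $S=\{\nu(x)=\nu\}=\{\operatorname{ord}\mathcal K\ge D\}$. Here $\mathcal K$ is the ideal associated to $X_j$ and $\nu$ in Section 6. In this neighbourhood, apply Lemma 7.1(a) to $\mathcal K$, $E_j$ and the compact set $S\cap K_j$. All centres lie over $S$, so the blowings-up extend by the identity over $M_j\setminus S$. They are then defined over a neighbourhood of $K_j$.

By Theorem 6.6, strict transforms exist at every step, and $\nu(x)=\nu$ on every centre. At the end, $\nu(x)<\nu$ at every point of the new set $\Sigma$.

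We must also check that the centres lie in the successive sets $\Sigma$. This is immediate if $\Sigma$ is the singular set, since $\nu$ detects smoothness.

For the geometric version, we omit further components of centres, as in Lemma 7.1. By Lemma 6.7(2), the geometrically smooth points form an open and closed part of the current maximal stratum. As soon as such a part appears, we leave it alone, omitting all later centres over it. The sequence is unchanged near the remaining part of the stratum. All retained centres then lie in $\Sigma$, and at the end we still have $\nu(x)<\nu$ on $\Sigma$.

By Lemma 5.1(2), finitely many such stages lead to $\Sigma(X_j)=\emptyset$, after shrinking.

**Normal crossings.** Now $N=|X_j|$ is a closed submanifold, on which $\nu(x)$ is locally constant. By Proposition 5.3(1) and (3), a local equation of $E_j$ is a nonzerodivisor in each completed local ring of $X_j$. It therefore lies in no minimal prime. By Lemma 6.7(1), $N\cap E_j$ is nowhere dense in $N$.

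Consider a blowing-up with smooth centre $C$ nowhere dense in $N$. A strict transform $X'$ exists by Corollary 6.3. Let $N'$ be the strict transform of the manifold $N$. Since the $F_l(z)$ in Lemma 6.7(1) have no common nontrivial zero, $|X'|\subset N'$.

Apply Theorem 6.6 near a point $a\in C$. The set where the invariant of $X'$ equals $\nu(a)$ is closed, and it contains the dense subset $N'\setminus\sigma^{-1}(C)$ of $N'$. So it contains $N'$. Hence $|X'|=N'$ and $\Sigma(X')=\emptyset$.

Apply Lemma 7.1(b) to $\mathcal K=\mathcal I_N$, $D=1$ and $E=E_j$. The weak transforms of $\mathcal I_N$ are the ideals of the strict transforms of $N$, and the preceding discussion applies at each step. At the end, the strict transform of $N$ meets none of the old hypersurfaces.

At each step, the equations of the new hypersurfaces through a point of the strict transform of $N$ have independent differentials on it. Indeed, suppose this holds at one step. The centre lies in the strict transform of $N$ and has only normal crossings with the new hypersurfaces. So all of these are coordinate subspaces in one coordinate system, and the chart formulas give the property at the next step. This proves (3), and completes the proof. $\square$

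*Proof of Theorem 3.4.* Use the canonical algorithm in Theorem 2.2. The ideals $\mathcal G_d$ and $\mathcal K$ depend only on the current ideal and on $\nu$. The strict transforms are given by the formulas in Corollary 6.3 and Theorem 6.6. The rules for omitting components of centres are intrinsic.

Over any open subset $V$, a stage of the first part of the proof is either trivial, or is the stage belonging to the maximum of $\nu(x)$ on the part of $\Sigma(X_j)$ over $V$. Once that part is empty, nothing changes over $V$ until the normal crossings step. By induction on the stages, the sequence over $V$, with empty blowings-up deleted, depends only on $(V,X|V)$ and is compatible with isomorphisms.

Lifts of isomorphisms are unique, since the complement of the exceptional divisor is dense. So the resolutions over an exhaustion of $M$ by relatively compact open sets glue to the required mapping. $\square$

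## References

Numbering in [BM2] and [BM3] follows the arXiv versions.

[BK] A. Belotto da Silva and A. Kiro, *Division and noetherianity in quasianalytic Denjoy–Carleman classes*, arXiv:2610.40265 (2026).

[Be] B. M. Bennett, *On the characteristic functions of a local ring*, Ann. of Math. 91 (1970), 25–87.

[BM1] E. Bierstone and P. D. Milman, *Uniformization of analytic spaces*, J. Amer. Math. Soc. 2 (1989), 801–836.

[BM2] E. Bierstone and P. D. Milman, *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. 128 (1997), 207–302.

[BM3] E. Bierstone and P. D. Milman, *Resolution of singularities in Denjoy–Carleman classes*, Selecta Math. (N.S.) 10 (2004), 1–28.

[BM4] E. Bierstone and P. D. Milman, *Malgrange division by quasianalytic functions*, arXiv:1606.07824.

[EV] S. Encinas and O. Villamayor, *A new proof of desingularization over fields of characteristic zero*, Rev. Mat. Iberoamericana 19 (2003), 339–353.

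[Hi1] H. Hironaka, *Resolution of singularities of an algebraic variety over a field of characteristic zero I, II*, Ann. of Math. 79 (1964), 109–326.

[Hi2] H. Hironaka, *Idealistic exponents of singularity*, in Algebraic Geometry, Johns Hopkins Univ. Press, 1977, 52–125.

[S] B. Singh, *Effect of a permissible blowing-up on the local Hilbert functions*, Invent. Math. 26 (1974), 201–212.

[T] V. Thilliez, *On closed ideals in smooth classes*, Math. Nachr. 227 (2001), 143–157.

[W] J. Włodarczyk, *Singular implicit and inverse function theorems. Strong resolution with normally flat centers*, arXiv:1510.03480.
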